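# Sharp Logarithmic Integrability of Random Fourier Series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nazarov, Nishry and Sodin proved that the logarithm of a normalized Rademacher Fourier series has $L^q$ norm $O(q^6)$, and that the power $6$ cannot be lowered below $2$. We show that the correct power is $2$, and we find the constant: the largest possible norm is asymptotic to $q^2/(e^2\log 2)$. This follows from a sharp distribution inequality for independent coefficients, which need not be symmetric or centered. We also extend the answer to Kahane's question on the range of random Taylor series to such coefficients, and we answer Nishry's question on half-Rademacher series.

## 1. Introduction

Jensen's formula turns the counting of zeros of a random Taylor series into the estimation of the logarithmic integral of a random Fourier series. For Gaussian coefficients this can be done one point at a time. A series with random signs may vanish at a given point with positive probability, so the average over the circle becomes essential. Our purpose is to determine how large the set can be on which such a series is small.

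### 1.1 Rademacher Fourier series - The sharp estimate

Let $\mathbb T=\mathbb R/\mathbb Z$ with Lebesgue measure $m$, let $(\Omega,\mathcal P)$ be a probability space, and put $Q=\Omega\times\mathbb T$, $\mu=\mathcal P\times m$. Write $e_k(\theta)=e^{2\pi\mathrm ik\theta}$. We consider series
$$f=\sum_{k\in\mathbb Z}a_k\xi_ke_k,\qquad \{a_k\}\in\ell^2(\mathbb Z),\tag{1.1}$$
with non-random $a_k$ and independent $\xi_k$. The series is *Rademacher* if the $\xi_k$ are uniform on $\{\pm1\}$. A *random constant* is an arbitrary measurable function $b=b(\omega)$.

Call $(f,b)$ *admissible* if $f$ is Rademacher, $\|f\|_{L^2(Q)}=1$, and $b$ is a random constant with $|b|\le\frac12$. For $0<t\le1$, let $\mathcal D(t)$ be the least number such that
$$\int_Q|f|^2\,d\mu\le\mathcal D(t)\int_E|f-b|^2\,d\mu$$
for all admissible pairs and all $E\subset Q$ with $\mu(E)\ge t$.

**Theorem 1.** *In the following statements the suprema are over admissible pairs, and $c,C>0$ are numerical constants.*

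*(i) For $L\ge2$,*
$$c\,e^{-2\sqrt{L\log2}}\le\sup\mu\{|f-b|\le e^{-L}\}\le\exp\Big(-2\sqrt{L\log2}+\frac{C\sqrt L}{\log L}\Big).$$

*(ii) For $q\ge1$ we have $\sup\int_Q|\log|f-b||^q\,d\mu\le(Cq)^{2q}$. Moreover,*
$$\sup\big\|\log|f-b|\big\|_{L^q(Q)}\sim\frac{q^2}{e^2\log2},\qquad q\to\infty.$$

*(iii) We have $\log\mathcal D(t)\le C\log^2(2/t)$, and $\log\mathcal D(t)\sim\dfrac{\log^2(1/t)}{2\log2}$ as $t\to0$.*

*All the lower bounds hold already with $b=0$.*

The bounds in [NNS] and [Ni, Theorems 1 and 5] are $(Cq)^{6q}$ and $C\log^6(2/t)$. The optimal power is asked for in [Ni, Section 6].

### 1.2 Kahane's question without symmetry

Our method applies to independent complex random variables which, for some $p,\delta\in(0,1)$, satisfy
$$\mathcal E|\xi_k|^2\le1,\qquad \mathcal P\{|\xi_k-z|\le\delta\}\le p\quad\text{for all }k\text{ and all }z\in\mathbb C.\tag{A}$$
The following statement was proved for symmetric coefficients in [NNS], in answer to a question of Kahane.

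**Theorem 2.** *Assume (A), and let $F(z)=\sum_{k\ge0}a_k\xi_kz^k$, where $\limsup|a_k|^{1/k}=1$ and $\sum|a_k|^2=\infty$. Then, almost surely, for every $b\in\mathbb C$,*
$$\sum_{|w|<1,\ F(w)=b}(1-|w|)=\infty,$$
*the solutions being counted with multiplicity.*

### 1.3 Half-Rademacher series

Another problem in [Ni, Section 6] asks whether some positive power of $|\log|g||$ is integrable when only the negative frequencies of $g$ carry random signs.

**Theorem 3.** *Let $g=\sum_{k<0}a_k\xi_ke_k+\sum_{k\ge0}a_ke_k$, with Rademacher $\xi_k$ and $0<\sum|a_k|^2<\infty$. Then $\log|g|\in L^q(Q)$ for every $0<q<1$.*

No $q>1$ works in general, as one sees by taking for $g$ an outer function in the Hardy space.

### 1.4 Notation

The expectation is denoted by $\mathcal E$. Positive constants $c,C$ may depend on $p$ and $\delta$, and on nothing else unless indicated. We put
$$\kappa=\log(1/p),\qquad D=\frac1{2\pi\mathrm i}\frac d{d\theta},\qquad P_T=\prod_{\lambda\in T}(D-\lambda).$$
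Thus $P_T$ annihilates $e_\lambda$ for $\lambda\in T$.

## 2. Logarithmic Integrability - Background and the Main Result

### 2.1 The result

For general coefficients the whole series may happen to be nearly constant. To allow for this, put $V_f^2=\sum_{k\ne0}|a_k\xi_k|^2$.

**Theorem 4.** *Assume (A). For every series (1.1), every random constant $b$, every $\tau>0$ and every $L\ge2$,*
$$\mu\big\{|f-b|\le\tau e^{-L},\ V_f\ge\tau\big\}\le\exp\Big(-2\sqrt{\kappa L}+\frac{C\sqrt L}{\log L}\Big).$$

The term $2\sqrt{\kappa L}$ is optimal whenever the $\xi_k$ have a common non-zero atom of mass $p$ (Section 6).

### 2.2 Background

The proof in [NNS] spreads an $L^2$ bound to larger and larger sets, by means of Nazarov's small shifts. As far as we know, the power $6$ has not been improved since; the recent paper [Kaw] uses the estimate in its original form. For independent anti-concentrated coefficients, the related question of strong natural boundaries was studied in [DV].

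We take a different route, which borrows several ideas:

- Removing frequencies by first order differential operators comes from Nazarov's proof of the Turán lemma [Na].
- The central index comes from Wiman–Valiron theory.
- The probability estimate inside Lemma 9 is a quantitative form of Odlyzko's bound on the number of sign vectors in a subspace [Od].
- Section 5.2 adapts an argument of Nguyen and Vu [NV, Lemma 9.2], who combined the Turán lemma with an inequality of Halász type.
- The example in Section 6 is that of [NNS, Ni], with its parameters optimized.

### 2.3 The basic tools

**Turán–Nazarov lemma** [Na, Chapter 1]. If a trigonometric polynomial $\phi$ has at most $d+1$ terms, $d\ge1$, then $\sup_{\mathbb T}|\phi|\le(C/m(E))^d\sup_E|\phi|$ whenever $m(E)>0$. In particular, if some coefficient of $\phi$ has modulus at least $\eta$, then
$$m\{|\phi|\le\varepsilon\}\le C(\varepsilon/\eta)^{1/d}.\tag{2.1}$$

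**Berry–Esseen bound.** If the $\varepsilon_k$ are independent random signs, $|z_k|\le\eta$ and $0<\sum|z_k|^2<\infty$, then for every $z\in\mathbb C$,
$$\mathcal P\Big\{\Big|\sum\varepsilon_kz_k-z\Big|\le2\eta\Big\}\le C\eta\Big(\sum|z_k|^2\Big)^{-1/2}.\tag{2.2}$$
This follows from the Berry–Esseen theorem for the real or the imaginary part, whichever has the larger variance.

**Landau's lemma** [Ti, §3.9, Lemma α]. Suppose that $\phi$ is analytic and $|\phi|<e^M|\phi(z_0)|$ in $|z-z_0|\le r$, where $M>1$. Let $\zeta$ run over its zeros in $|z-z_0|\le r/2$. Then
$$\Big|\frac{\phi'(z)}{\phi(z)}-\sum_\zeta\frac1{z-\zeta}\Big|\le\frac{CM}r,\qquad|z-z_0|\le r/4.$$
By Jensen's formula, there are at most $M/\log2$ such zeros.

### 2.4 An overview of the proof

The main case is a sum of about $L^{3/5}$ terms. We look at it on intervals shrinking to $\theta$, and reveal each frequency when its scale is reached. At every scale there is an approximate order of vanishing, the central index.

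Smallness has two costs. If the index stays high while the interval shrinks by a factor $e^{-u}$, then $\theta$ must lie near a zero of the part already revealed, and this costs about $e^{-u}$ in measure. Raising the index to the value $v$ costs about $p^v$ in probability. We arrange the conditioning so that these costs multiply. To reach the level $e^{-L}$ one needs roughly $uv\ge L$, and then $u+\kappa v\ge2\sqrt{\kappa L}$.

## 3. Logarithmic Integrability - The Central Index

Nothing in this section is random. Let $g$ be a trigonometric polynomial, and let $R>0$ exceed the moduli of its frequencies. Put
$$M_R(g;y)=\max_{j\ge0}|D^jg(y)|R^{-j},$$
and let $\nu_R(g;y)$ be the largest $j$ attaining the maximum, with $\nu_R(0;y)=0$. We omit $y$ when it is fixed. Then $M_R$ is a norm, $M_R(Dg)\le RM_R(g)$, and
$$(R'/R)^{\nu_{R'}(g)}M_{R'}(g)\le M_R(g)\le(R'/R)^{\nu_R(g)}M_{R'}(g),\qquad R\le R'.\tag{3.1}$$
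In particular, $\nu_R$ does not increase with $R$. Taylor's formula gives
$$M_R(g;z)\le e^{2\pi R|z-y|}M_R(g;y),\qquad z\in\mathbb C.\tag{3.2}$$

**Lemma 5.** *Let the spectrum of $g$ lie in $[-R/4n,R/4n]$, let $|T|=t\le n$, and let $R'\ge3R$.*

*(i) If $T\subset[-R/4n,R/4n]$, then*
$$M_R(g)\le2(R'/R)^{t+\nu_R(P_Tg)}M_{R'}(g),\qquad\nu_{R'}(g)\le t+\nu_R(P_Tg).$$

*(ii) If $|\lambda|\ge4nR'$ for all $\lambda\in T$, then $\nu_{R'}(g)\le\nu_R(P_Tg)$.*

*(iii) If $g$ has at most $n$ frequencies, then $\nu_R(g)\le n$.*

*Proof.* Assume $g\ne0$, and let $S\in\{R,R'\}$. Note that $(1+1/4n)^n<4/3$.

In case (i), expanding $P_T$ gives $M_S(P_Tg-D^tg)\le\frac13S^tM_S(g)$. If $\nu_R(g)\ge t$, then $M_R(D^tg)=R^tM_R(g)$, and so
$$M_R(P_Tg)\ge\tfrac23R^tM_R(g),\qquad M_{R'}(P_Tg)\le\tfrac43R'^{\,t}M_{R'}(g).\tag{3.3}$$
The first inequality in (i) now follows from (3.1) for $P_Tg$. If $\nu_R(g)<t$, it follows from (3.1) for $g$. The second inequality follows from the first and (3.1), since $R'/R>2$ and the indices are integers.

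In case (ii), the function $\tilde g=\prod_{\lambda\in T}(1-D/\lambda)g$ is a non-zero multiple of $P_Tg$, and $M_S(\tilde g-g)\le\frac13M_S(g)$. Hence $M_R(g)\le2(R'/R)^{\nu_R(\tilde g)}M_{R'}(g)$, and we conclude as before.

For (iii), let $T$ be the spectrum of $g$. Then $P_Tg=0$, so (3.3) rules out $\nu_R(g)\ge|T|$. ∎

**Lemma 6.** *Let $g$ have at most $n$ frequencies, all in $[-\rho/4n,\rho/4n]$. Let $J$ be an interval of length at most $1/\rho$, and let $R/\rho$ exceed a suitable numerical constant. Then $\{y\in J:\nu_R(g;y)\ge1\}$ can be covered by $Cn^2$ intervals of length $Cn/R$.*

*Proof.* Suppose $j=\nu_R(g;y)\ge1$. Then $j\le n$, and $\phi=D^{j-1}g\not\equiv0$ satisfies $|\phi'(y)|\ge2\pi R|\phi(y)|$. We treat each of these at most $n$ functions $\phi$ separately.

Fix $x\in J$, and put $r=n/\rho$, $M=M_\rho(\phi;x)$, $\nu=\nu_\rho(\phi;x)\le n$. By Cauchy's estimate there is a point $z_0$ with $|z_0-x|\le r$ and
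$$|\phi(z_0)|\ge|\phi^{(\nu)}(x)|\,r^\nu/\nu!=M(2\pi n)^\nu/\nu!\ge M.$$
By (3.2), $|\phi|\le e^{18\pi n}M$ in $|z-z_0|\le8r$. Since $J\subset\{|z-z_0|\le2r\}$, Landau's lemma provides at most $Cn$ zeros $\zeta$ such that either $y$ is one of them, or
$$\sum_\zeta|y-\zeta|^{-1}\ge2\pi R-C\rho\ge R.$$
In both cases $y$ is within $Cn/R$ of one of these zeros. ∎

## 4. Logarithmic Integrability - Sums with Few Terms

**Proposition 7.** *Let $L$ be large, and let $n$ be an integer with $L^{3/5}\le n\le2L^{3/5}$. Let $\Lambda\subset\mathbb Z\setminus\{0\}$ have at most $n-2$ elements, let $\beta\in\mathbb Z\setminus(\Lambda\cup\{0\})$, and let*
$$g=1+\sum_{\lambda\in\Lambda}c_\lambda\xi_\lambda e_\lambda,\qquad c_\lambda\in\mathbb C.$$
*Suppose that $\xi_\lambda$ is non-random for $\lambda$ in a set $Z\subset\Lambda$. Suppose that the other $\xi_\lambda$ are independent, satisfy $|\xi_\lambda|\le n$, and obey the second condition in (A). Then for every random constant $b$,*
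$$\mu\{|g-be_\beta|\le e^{-L}\}\le p^{-|Z|}\exp\big(-2\sqrt{\kappa L}+CL^{2/5}\log L\big).$$
*The constants are uniform for $p$ in a compact subset of $(0,1)$.*

The proof occupies the rest of this section.

### 4.1 The scales and the filtration

Put
$$K=n^3,\qquad\ell=\lceil\sqrt n\,\rceil,\qquad H=K^{3\ell},\qquad h=\log H,\qquad R_i=K^{-3j_0}H^i\quad(i\ge0),$$
where $j_0\in\{1,\dots,\ell\}$. Split $\Lambda$ into the blocks
$$B_i=\{\lambda\in\Lambda:R_{i-1}<|\lambda|\le R_i\},\qquad i\ge1.$$
Let $F_i$ consist of those $\lambda\in B_i$ for which $\lambda\in Z$ or $|\lambda|\le K^3R_{i-1}$. The sets $\bigcup_i(R_{i-1},K^3R_{i-1}]$ corresponding to different $j_0$ are disjoint. Hence we can fix $j_0$ so that
$$\sum_i|F_i|\le|Z|+\sqrt n.\tag{4.1}$$

Put $G=g-be_\beta$, and let $\tilde B_i$ be the blocks of $\Lambda\cup\{\beta\}$, defined in the same way. We remove the high frequencies by setting
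$$G_i=\prod_{\substack{\lambda\in\Lambda\cup\{\beta\}\\|\lambda|>R_i}}\Big(1-\frac D\lambda\Big)G,\qquad g_i=\Big(1-\frac D\beta\Big)\prod_{\substack{\lambda\in\Lambda\\|\lambda|>R_i}}\Big(1-\frac D\lambda\Big)g.$$
Both functions have constant term $1$ and spectrum in $[-R_i,R_i]$. In particular $G_0=g_0=1$. Up to non-zero constant factors, $g_{i-1}=P_{B_i}g_i$ and $G_{i-1}=P_{\tilde B_i}G_i$. Also,
$$g_i=G_i\ \text{ if }|\beta|>R_i,\qquad g_i=(1-D/\beta)G_i\ \text{ otherwise}.\tag{4.2}$$
The advantage of $g_i$ is that it does not involve $b$.

Let $J_0=[0,1)$. For $i\ge1$, partition $[0,1)$ into $K^3R_i$ equal intervals, and let $J_i$ be the one containing $\theta$. These partitions are nested. Define the following functions on $Q$:
$$\nu_i=\max_{y\in J_i}\nu_{K^2R_i}(g_i;y),\qquad\tilde\nu_i=\max_{y\in J_i}\nu_{K^2R_i}(G_i;y).$$
They are at most $n$, and $\nu_0=\tilde\nu_0=0$.

Let $\mathcal F_i$ be the $\sigma$-algebra generated by $J_i$ and the $\xi_\lambda$ with $|\lambda|\le R_i$. Let $\mathcal F_i'$ be generated by $J_i$ and the $\xi_\lambda$ with $|\lambda|\le R_{i-1}$. Then $\mathcal F_{i-1}\subset\mathcal F_i'\subset\mathcal F_i$, and $\nu_i$ is $\mathcal F_i$-measurable. Call a step $i\ge1$ *active* if $\nu_i>|B_i|$.

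### 4.2 The cost of an active step

**Lemma 8.** *The event that $i$ is active is contained in an event $A_i\in\mathcal F_i'$ such that $\mu(A_i\mid\mathcal F_{i-1})\le K^4/H$ and $\nu_{i-1}\ge1$ on $A_i$.*

*Proof.* Let $A_i$ be the event that $\nu_{KR_i}(g_{i-1};y)\ge1$ for some $y\in J_i$. By Lemma 5(i),
$$\nu_{K^2R_i}(g_i;y)\le|B_i|+\nu_{KR_i}(g_{i-1};y),\tag{4.3}$$
so $A_i$ occurs whenever $i$ is active. Since $KR_i\ge K^2R_{i-1}$ and $J_i\subset J_{i-1}$, we have $\nu_{i-1}\ge1$ on $A_i$. In particular $A_1$ is empty.

For $i\ge2$, condition on $\mathcal F_{i-1}$. Apply Lemma 6 to $g_{i-1}$ on $J_{i-1}$, with $\rho=KR_{i-1}$ and $R=KR_i$. The covering intervals meet at most $Cn^2\cdot nK^2\le K^4$ of the $H$ equally likely choices of $J_i$. ∎

We note for later use that (4.3) also gives
$$\nu_i\le\nu_{i-1}+|B_i|.\tag{4.4}$$

### 4.3 The cost of raising the index

The next lemma is the key step. It needs no lower bound on the coefficients $c_\lambda$.

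**Lemma 9.** *For every integer $d\ge1$,*
$$\mu\big(\nu_i\ge\nu_{i-1}+|F_i|+d\ \big|\ \mathcal F_i'\big)\le p^d.$$

*Proof.* By (4.4), we may assume that $d\le|B_i\setminus F_i|$. Condition on $\mathcal F_i'$, and put $R=KR_i$, $R'=K^2R_i$. Write
$$g_i=u+\sum_{\lambda\in B_i}\xi_\lambda v_\lambda,$$
where $u$ is now a fixed polynomial with spectrum in $[-R_{i-1},R_{i-1}]$, and $v_\lambda$ is a fixed multiple of $e_\lambda$.

Suppose that $F_i\subset T\subset B_i$. Then $P_{B_i\setminus T}P_Tu$ is a non-zero multiple of $g_{i-1}$, and all elements of $B_i\setminus T$ have modulus greater than $K^3R_{i-1}$. Apply Lemma 5(ii) to $P_Tu$ at the scales $K^2R_{i-1}$ and $3K^2R_{i-1}$. Since $R\ge3K^2R_{i-1}$, we get
$$\nu_R(P_Tu;y)\le\nu_{i-1},\qquad y\in J_i.\tag{4.5}$$

*Selection of $d$ frequencies.* Let $\|\cdot\|=M_{R'}(\cdot\,;x)$, where $x$ is the left endpoint of $J_i$. By (3.2), for every $y\in J_i$ this norm is within a factor $2$ of $M_{R'}(\cdot\,;y)$.

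Start with $T_0=F_i$, and write $W_l=\operatorname{span}\{e_\lambda:\lambda\in T_l\}$. For $l=1,\dots,d$, choose $\lambda_l\in B_i\setminus T_{l-1}$ to maximize $\operatorname{dist}(v_\lambda,W_{l-1})$. Call the maximum $\Delta_l$, and put $T_l=T_{l-1}\cup\{\lambda_l\}$. Then $\Delta_1\ge\dots\ge\Delta_d=:\Delta$. We claim that
$$\mathcal P\{\|g_i\|<\delta\Delta/2\}\le p^d.\tag{4.6}$$

We may assume $\Delta>0$. Fix all the variables except $\xi_{\lambda_1},\dots,\xi_{\lambda_d}$. The event in (4.6) implies each of the events
$$E_l=\{\operatorname{dist}(g_i,W_{l-1})<\delta\Delta/2\},\qquad1\le l\le d.$$
The event $E_l$ depends only on $\xi_{\lambda_l},\dots,\xi_{\lambda_d}$. Given $\xi_{\lambda_{l+1}},\dots,\xi_{\lambda_d}$, any two values $z,z'$ of $\xi_{\lambda_l}$ for which it occurs satisfy $|z-z'|\Delta_l<\delta\Delta$, hence $|z-z'|<\delta$. So its conditional probability is at most $p$. Revealing the variables in the order $l=d,\dots,1$ proves (4.6).

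*The complementary event.* Now assume that $\|g_i\|\ge\delta\Delta/2$. Put $T=T_{d-1}$ and $t=|T|=|F_i|+d-1$. By the choice of $\lambda_d$, for each $\lambda\in B_i\setminus T$ there is $r_\lambda\in v_\lambda+W_{d-1}$ with
$$\|r_\lambda\|\le\Delta\le2\|g_i\|/\delta.$$
Thus
$$g_i=u'+\sum_{\lambda\in B_i\setminus T}\xi_\lambda r_\lambda,\qquad u'\in u+W_{d-1}.$$
Since $|\xi_\lambda|\le n$ here, the norms of all the summands, including $u'$, add up to at most $(1+4n^2/\delta)\|g_i\|$.

If $\psi$ is one of these summands, then $P_T\psi$ is either $P_Tu$ or a multiple of a single exponential, whose central index is $0$. By (4.5) and Lemma 5(i),
$$M_R(\psi;y)\le2K^{t+\nu_{i-1}}M_{R'}(\psi;y),\qquad y\in J_i.$$
Summing over $\psi$, and using that $n$ is large, we obtain
$$M_R(g_i;y)\le8(1+4n^2/\delta)K^{t+\nu_{i-1}}M_{R'}(g_i;y)<K^{t+\nu_{i-1}+1}M_{R'}(g_i;y).$$
By (3.1), $\nu_i\le t+\nu_{i-1}<\nu_{i-1}+|F_i|+d$. Together with (4.6), this proves the lemma. ∎

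### 4.4 From the indices to the size of $G$

Let $s$ be the number of active steps, let $\tilde s$ be the number of $i\ge1$ with $\tilde\nu_i>|\tilde B_i|$, and let $\nu^*=\max_i\nu_i$.

**Lemma 10.** $\log(1/|G(\theta)|)\le h(s\nu^*+\tilde s+4n)$.

*Proof.* Put $S_i=3K^2R_i$, $t_i=M_{S_i}(G_i;\theta)$ and $\gamma_i=\nu_{S_i}(G_i;\theta)$. Then $t_0=1$ and $t_i\to|G(\theta)|$. Each factor $1-D/\lambda$ with $\lambda\in\tilde B_i$ multiplies $M_{S_i}$ by at most $1+3K^2H\le H^2$. Hence, by (3.1),
$$t_{i-1}\le H^{\gamma_{i-1}}M_{S_i}(G_{i-1};\theta)\le H^{\gamma_{i-1}+2|\tilde B_i|}\,t_i.$$
It follows that $\log(1/|G(\theta)|)\le h(\sum\gamma_i+2n)$.

Clearly $\gamma_i\le\tilde\nu_i$. By (4.2) and Lemma 5(i), also $\gamma_i\le\nu_i+1$. Therefore
$$\sum\gamma_i\le\sum\nu_i+\#\{i:\tilde\nu_i\ge1\}\le(s\nu^*+n)+(\tilde s+n).\qquad∎$$

### 4.5 End of the proof of Proposition 7

Suppose that $i$ is active. Then $\nu_{i-1}\ge1$ by Lemma 8, so either $i-1$ is active or $B_{i-1}\ne\emptyset$. There are fewer than $n$ non-empty blocks. Hence there are at most $n^\sigma$ possibilities for the first $\sigma$ active steps. By Lemma 8 and successive conditioning,
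$$\mu\{s\ge\sigma\}\le(nK^4/H)^\sigma.$$
In particular, $s<\infty$ almost everywhere.

This argument, including Lemma 8, used only the randomness of $\theta$. So it applies, for each fixed $\omega$, to $G_i$, $\tilde B_i$ and $\tilde\nu_i$. This gives
$$\mu\{\tilde s\ge n\}\le(nK^4/H)^n\le e^{-n}.\tag{4.7}$$

Next we show that
$$\mu\{s=\sigma,\ \nu^*=v\}\le(K^5/H)^\sigma\,n^{\sqrt n}\,p^{\,v-2\sqrt n-|Z|}.\tag{4.8}$$
Consider a point of this event. If $v>\sqrt n$, choose $i''$ with $\nu_{i''}=v$, and let $i'<i''$ be the last index with $\nu_{i'}\le\sqrt n$. Every step $i\in(i',i'']$ is active or has $|B_i|>\sqrt n$, so there are at most $\sigma+\sqrt n$ such steps. Put $d_i=\nu_i-\nu_{i-1}-|F_i|$, and let $U$ be the set of pairs $(i,d_i)$ with $i'<i\le i''$ and $d_i\ge1$. If $v\le\sqrt n$, let $U=\emptyset$. In both cases, (4.1) gives
$$\sum_{(i,d)\in U}d\ge v-2\sqrt n-|Z|.$$

By (4.4), each pair $(i,d)\in U$ satisfies $1\le d\le|B_i|$, and there are fewer than $n$ pairs with this property. So there are at most $n^{\sigma+\sqrt n}$ possibilities for $U$. There are at most $n^\sigma$ possibilities for the set $I$ of active steps.

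Fix $I$ and $U$, and condition successively along $\dots\subset\mathcal F_{i-1}\subset\mathcal F_i'\subset\mathcal F_i\subset\cdots$. Lemmas 8 and 9 give
$$\mu\Big(\bigcap_{i\in I}A_i\cap\bigcap_{(i,d)\in U}\{\nu_i\ge\nu_{i-1}+|F_i|+d\}\Big)\le(K^4/H)^\sigma\prod_{(i,d)\in U}p^d.$$
Since $n^2\le K$, this proves (4.8).

Finally, suppose that $|G|\le e^{-L}$, $\tilde s<n$, $s=\sigma$ and $\nu^*=v$. By Lemma 10, $h\sigma v\ge L-5nh$. Since $K^6/H=e^{-(1-2/\ell)h}$, the inequality of arithmetic and geometric means yields
$$(K^5/H)^\sigma p^v=K^{-\sigma}e^{-(1-2/\ell)h\sigma-\kappa v}\le K^{-\sigma}\exp\Big(-2\sqrt{\kappa(1-2/\ell)(L-5nh)}\Big).$$
Here $nh=O(L^{9/10}\log L)$ and $1/\ell\le L^{-3/10}$, so the last exponent is $-2\sqrt{\kappa L}+O(L^{2/5}\log L)$. We now sum (4.8) over these $\sigma\ge1$ and $v\le n$, and add (4.7). As $\sqrt n\log n=O(L^{2/5})$, the proposition follows. ∎

## 5. Logarithmic Integrability - Proof of Theorem 4

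We may assume that $L$ is large and $\tau=1$. Absorbing $a_0\xi_0$ into $b$, we also assume that $a_0=0$. Put
$$X=4\sqrt{\kappa L},\qquad n=\lceil L^{3/5}\rceil,\qquad j=\Big\lceil\frac{10X}{\log L}\Big\rceil,\qquad\eta=e^{-L}L^{6j^2}.$$
Note that $\log\eta=-L+O(L/\log L)$. Let
$$S=\{k:|a_k|\ge\eta\},\qquad w^2=\sum_{k\notin S}|a_k|^2.$$
We distinguish three cases, according to the sizes of $S$ and $w$.

### 5.1 Two preliminary reductions

In the first two cases we eliminate $b$ by the Cauchy–Schwarz inequality:
$$\mu\{|f-b|\le e^{-L}\}^2\le\Pi:=(\mathcal P\times m\times m)\{|f(\theta)-f(\theta')|\le2e^{-L}\}.$$
It then suffices to prove that $\Pi\le Ce^{-X}$.

To introduce random signs, let $\xi_k'$ be independent copies of the $\xi_k$, and put $\zeta_k=\frac12(\xi_k-\xi_k')$. For $k$ in a finite set $Y\subset\mathbb Z\setminus\{0\}$, replace $\xi_k$ by $\frac12(\xi_k+\xi_k')+\varepsilon_k\zeta_k$, where the $\varepsilon_k$ are new independent signs. This does not change the law of $f$.

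Call $k\in Y$ *good* if $\delta/2\le|\zeta_k|\le\sqrt{2/(1-p)}$. These events are independent. By (A) and Chebyshev's inequality, each has probability at least $(1-p)/2$. Conditionally on everything except the signs at the good indices,
$$f(\theta)-f(\theta')=\Psi(\theta,\theta')+\sum_{k\text{ good}}\varepsilon_ka_k\zeta_k\big(e_k(\theta)-e_k(\theta')\big),\tag{5.1}$$
with a fixed function $\Psi$.

### 5.2 Many large coefficients: $|S|\ge n$

Take $Y\subset S$ with $|Y|=n$. By Hoeffding's inequality, outside an event of probability $e^{-cn}$ the number $n'$ of good indices is at least $cn$.

Consider two sign vectors at Hamming distance between $1$ and $2j$. The corresponding values of (5.1) differ by $\phi(\theta)-\phi(\theta')$, where $\phi$ is one of at most $(2n+1)^{2j}\le L^{2j}$ polynomials. Each $\phi$ has between $1$ and $2j$ frequencies, all non-zero, with coefficients of modulus at least $\delta\eta$. For fixed $\theta'$, (2.1) gives
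$$m\{\theta:|\phi(\theta)-\phi(\theta')|\le4e^{-L}\}\le C\Big(\frac{4e^{-L}}{\delta\eta}\Big)^{1/(2j)}\le CL^{-3j}.$$

So, outside a set of pairs $(\theta,\theta')$ of measure $CL^{-j}$, the sign vectors for which (5.1) has modulus at most $2e^{-L}$ are at mutual distances greater than $2j$. The Hamming balls of radius $j$ around them are disjoint. Hence the proportion of such vectors is at most
$$\binom{n'}j^{-1}\le(j/n')^j\le L^{-j/10}\le e^{-X}.$$
Thus $\Pi\le Ce^{-X}$.

### 5.3 A large tail: $w\ge\eta e^{2X}$

Take $Y$ disjoint from $S$, with $\sum_{k\in Y}|a_k|^2\ge w^2/2$. The random variable $W=\sum_{k\text{ good}}|a_k|^2$ has mean at least $(1-p)w^2/4$ and variance at most $\eta^2w^2$. So $W\ge cw^2$ outside an event of probability $Ce^{-4X}$.

For each $k\ne0$, the set of pairs with $|e_k(\theta)-e_k(\theta')|\le e^{-X}$ has measure at most $e^{-X}$. By Markov's inequality, outside a set of pairs of measure $2e^{-X}$, the good indices with this property contribute at most half of $W$.

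For the remaining pairs, the coefficients of the signs in (5.1) are bounded by $C\eta$, and their squared moduli add up to at least $cw^2e^{-2X}\ge c\eta^2e^{2X}$. Since $e^{-L}\le\eta$, (2.2) gives $\Pi\le Ce^{-X}$.

### 5.4 The remaining case: $|S|<n$ and $w<\eta e^{2X}$

Let $f_S=\sum_{k\in S}a_k\xi_ke_k$ and $Z=\{k\in S:|\xi_k|>n\}$. Outside a subset of $Q$ of measure $Ce^{-X}$, we have
$$|f-f_S|\le\eta e^{3X},\qquad\sum_{k\notin S}|a_k\xi_k|^2\le\tfrac14,\qquad|Z|<j.$$
The first two bounds follow from Chebyshev's inequality. The third follows from $\mathcal P\{|Z|\ge j\}\le n^j\cdot n^{-2j}$.

If in addition $V_f\ge1$ and $|f-b|\le e^{-L}$, then there is $k_0\in S$ such that
$$|a_{k_0}\xi_{k_0}|\ge\frac1n,\qquad\Big|\frac{f_S-b}{a_{k_0}\xi_{k_0}e_{k_0}}\Big|\le2n\eta e^{3X}=:e^{-L'}.\tag{5.2}$$
Here $L'=L-O(L/\log L)$.

Fix $k_0$. Condition on the set $Z$ and on the $\xi_k$ with $k\in Z\cup\{k_0\}$, assuming $|Z|<j$ and the first inequality in (5.2). The other $\xi_k$, $k\in S$, remain independent and are bounded by $n$. They satisfy the second condition in (A) with $p/(1-n^{-2})$ in place of $p$.

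The quotient in (5.2) has the form treated in Proposition 7, with $\Lambda=(S\setminus\{k_0\})-k_0$ and $\beta=-k_0$. Hence the conditional measure of (5.2) is at most
$$p^{-j}\exp\big(-2\sqrt{\kappa L}+C\sqrt L/\log L\big).$$
Since $j=O(\sqrt L/\log L)$ and there are fewer than $n$ choices of $k_0$, Theorem 4 follows. ∎

## 6. On the Constant in Theorem 4 - Proof of Theorem 1

### 6.1 An example

Suppose that $\mathcal P\{\xi_k=z\}=p$ for all $k$, where $z\ne0$. Let $N=\lceil\sqrt{L/\kappa}\,\rceil$ and
$$f=\sum_{k=0}^N(-1)^k\binom Nk\xi_{k+1}e_{k+1}.$$
With probability $p^{N+1}$, all the variables involved equal $z$. Then $V_f\ge|z|$ and $|f(\theta)|=|z|\,|2\sin\pi\theta|^N$, which is at most $|z|e^{-L}$ for $|\theta|\le e^{-L/N}/(2\pi)$. So, for $\tau=|z|$, the measure in Theorem 4 is at least
$$\pi^{-1}p^{N+1}e^{-L/N}\ge\pi^{-1}p^2e^{-2\sqrt{\kappa L}}.$$

### 6.2 Proof of Theorem 1

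Random signs satisfy (A) with $p=\delta=\frac12$.

(i) The example has $\|f\|_2\ge1$, so normalizing it gives the lower bound. For the upper bound, let $L$ be large, and note that $\tau=V_f=(1-|a_0|^2)^{1/2}$ is non-random. If $\tau\ge e^{-2\sqrt L}$, apply Theorem 4 with $L-2\sqrt L$ in place of $L$. Otherwise $|a_0\xi_0-b|\ge0.4$, so $|f-b|\le e^{-L}$ forces $|f-a_0\xi_0|\ge\frac14$. This happens on a set of measure at most $16e^{-4\sqrt L}$.

(ii) For every $0<\gamma<2\sqrt{\log2}$, part (i) gives
$$\int_Q(\log^-|f-b|)^q\,d\mu\le C_\gamma\int_0^\infty qL^{q-1}e^{-\gamma\sqrt L}\,dL=C_\gamma\,\Gamma(2q+1)\,\gamma^{-2q}.$$
Since $\|f-b\|_2\le\frac32$, the positive part of the logarithm contributes at most $(Cq)^q$. Stirling's formula gives both upper bounds. The example with $L=q^2/\log2$ has $\|\log|f|\|_q\ge L(ce^{-2q})^{1/q}$, which gives the lower bound.

(iii) Choose the least $L\ge2$ for which the upper bound in (i) is at most $t/2$. Then $L\le C\log^2(2/t)$, and $L\sim\log^2(1/t)/(4\log2)$ as $t\to0$. If $\mu(E)\ge t$, then $\int_E|f-b|^2\,d\mu\ge\frac t2e^{-2L}$, which gives the upper bounds. Conversely, for small $t$, define $L$ by $ce^{-2\sqrt{L\log2}}=t$. The normalized example, with $E=\{|f|\le e^{-L}\}$, shows that $\mathcal D(t)\ge e^{2L}$. ∎

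## 7. Kahane's Problem - Proof of Theorem 2

Since $\mathcal E|\xi_k|^2\le1$, the series $F$ converges in the unit disk almost surely. Since $\mathcal P\{|\xi_k|>\delta\}\ge1-p$, we have $\sum\mathcal E\min(1,|a_k\xi_k|^2)=\infty$. By independence, $\sum|a_k\xi_k|^2=\infty$ almost surely. Writing $F_r(\theta)=F(re^{2\pi\mathrm i\theta})$, we conclude that $V_{F_r}\to\infty$ almost surely as $r\to1$.

Put
$$I(r)=\inf_{b\in\mathbb C}\int_{\mathbb T}\log|F_r-b|\,dm.$$
This is a non-decreasing function of $r$. The integral is upper semicontinuous in $b$, so the infimum may be taken over a countable dense set.

Fix $r<1$ and $\tau>1$. On the event $\{I(r)<\frac12\log\tau\}$ we can therefore choose $b$ measurably so that $\int\log^-|(F_r-b)/\tau|\,dm>\frac12\log\tau$. Put $b=0$ elsewhere. Integrating the bound of Theorem 4 over $L$ gives
$$\mathcal E\Big\{\mathbf 1_{\{V_{F_r}\ge\tau\}}\int_{\mathbb T}\log^-\Big|\frac{F_r-b}\tau\Big|\,dm\Big\}\le C.$$
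Hence
$$\mathcal P\{I(r)<\tfrac12\log\tau\}\le\mathcal P\{V_{F_r}<\tau\}+C/\log\tau.$$
Letting $r\to1$ and then $\tau\to\infty$, we see that $I(r)\to\infty$ almost surely. By Jensen's formula, on this event the zeros of every function $F-b$ violate the Blaschke condition. ∎

## 8. Half-Rademacher Series - Proof of Theorem 3

Here the role of Proposition 7 is played by a non-random lemma. Its bound depends on the number of negative frequencies, but not on their size.

**Lemma 11.** *Suppose that $\|G\|_{L^2(\mathbb T)}\le1$, that $\widehat G(0)\ne0$, and that $G$ has at most $d$ negative frequencies, $d\ge1$. Then*
$$I(G):=\int_{\mathbb T}\log\frac1{|G|}\,dm\le2\log\frac1{|\widehat G(0)|}+2d(2+\log8d).$$

*Proof.* If $G$ has no negative frequencies, then $I(G)\le\log(1/|\widehat G(0)|)$ by Jensen's inequality for the Hardy space. Otherwise, let $-\lambda$ be the lowest frequency, and put
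$$G_1=\sum_k(1+k/\lambda)e^{-k/\lambda}\,\widehat G(k)\,e_k.$$
Since $0\le(1+x)e^{-x}\le1$ for $x\ge-1$, we have $\|G_1\|_2\le1$. Moreover, $\widehat{G_1}(0)=\widehat G(0)$, and $G_1$ has one negative frequency fewer than $G$.

The function $\Phi=e_\lambda G$ belongs to the Hardy space, so $I(G)$ is finite. Its periodic extension to the upper half-plane satisfies $\log|\Phi|\le U^+-U^-$, where $U^\pm$ are the Poisson integrals of $\log^\pm|G|$. With $y=1/(2\pi\lambda)$, we have $|G_1(\theta)|=e\,y\,|\Phi'(\theta+\mathrm iy)|$.

Let $\varepsilon=1/(8d)$. Apply Cauchy's estimate on the circle of radius $\varepsilon y$ around $\theta+\mathrm iy$, and Harnack's inequality to $U^\pm$. This gives
$$\log|G_1(\theta)|\le1+\log\frac1\varepsilon+\big[U^+-U^-+4\varepsilon(U^++U^-)\big](\theta+\mathrm iy).$$
Integrating over $\theta$ and using $\int\log^+|G|\,dm\le\frac12$, we get
$$(1-4\varepsilon)I(G)\le I(G_1)+2+\log8d.$$
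After at most $d$ such steps, with the same $\varepsilon$, no negative frequency remains. Since $(1-4\varepsilon)^d\ge\frac12$, the lemma follows. ∎

*Proof of Theorem 3.* Normalize so that $\sum|a_k|^2=1$, and fix $k_0$ with $a_{k_0}\ne0$. It suffices to show that, for large $L$,
$$\mu\{|g|\le e^{-L}\}\le C_g\,L^{-1}\log^2L.\tag{8.1}$$
Put $d=\lceil\log_2L\rceil$, $\eta=e^{-L/2}$, $S=\{k<0:|a_k|\ge\eta\}$ and $w^2=\sum_{k<0,\,k\notin S}|a_k|^2$.

Suppose first that $|S|\ge d$. Choose $d$ indices in $S$, and fix all the other signs. The differences between the $2^d$ resulting functions form a family of at most $3^d$ polynomials. By (2.1), outside a set of $\theta$ of measure $C3^de^{-L/(2d)}$, all of them exceed $2e^{-L}$ in modulus. For such $\theta$, at most one choice of signs gives $|g|\le e^{-L}$. So the LHS of (8.1) is at most $2^{-d}+C3^de^{-L/(2d)}\le C/L$.

If $w\ge\eta L$, the same bound follows from (2.2), applied for each $\theta$.

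In the remaining case, let $G$ be $g$ with the terms $k<0$, $k\notin S$, deleted. By Chebyshev's inequality, $|g-G|\le e^{-L/3}$ outside a set of measure $L^2e^{-L/3}$. For every $\omega$, the function $e_{-k_0}G$ has at most $d+|k_0|$ negative frequencies, and its constant term has modulus $|a_{k_0}|$. Lemma 11 gives $\int\log^-|G|\,dm\le C_g\,d\log d$. Therefore
$$m\{|G|\le2e^{-L/3}\}\le C_gL^{-1}d\log d,$$
and (8.1) follows. ∎

## 9. Some open problems

We do not know whether the error term in Theorem 1(i) can be reduced to $O(\log L)$. Its present size comes from the reduction in Section 5, while Proposition 7 has a smaller error.

The case $q=1$ of Theorem 3 remains open. Our argument also says nothing about the non-random half-lacunary series of [Ni, Section 6], since two of the three cases in the proof use the random signs.
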